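\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\ol}[1]{\overline{#1}}

\title[Conjugacy in two-dimensional groups]
{The conjugacy problem in two-dimensional groups\\
with quadratic Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}

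\begin{document}

\begin{abstract}
Let \(G\) be a finitely presented group of cohomological dimension at most two
whose Dehn function is at most quadratic. We prove that \(G\) has solvable
conjugacy problem. This establishes the two-dimensional case of a conjecture of
Rips, which Olshanskii and Sapir showed to be false in general. It also solves
the conjugacy problem for automatic groups of cohomological dimension two.

The proof uses no splitting or normal form. In dimension two every loop has a
canonical homological filling. This allows us to choose a conjugating path along
which, most of the time, some power of the given element has small displacement.
We remove the powers by working over a field of rational functions.

We also prove that cyclic subgroups of an automatic group of any finite
cohomological dimension are at most polynomially distorted. Such a group cannot
contain \(BS(1,2)\), which answers a question of Gersten in finite dimension.
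\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statement and outline}

Solutions to the conjugacy problem usually depend on detailed knowledge of the
group. For the suspension \(G\rtimes_\phi\Z\) of a torsion-free one-ended
hyperbolic group, Martino \cite{Martino} uses the JSJ decomposition and
Nielsen--Thurston theory. For free-by-cyclic groups, Bogopolski, Martino,
Maslakova and Ventura \cite{BMMV} use algorithms which come from train tracks.
One would like to know when coarse geometry alone is enough.

Two long-standing questions make this precise. Rips conjectured that every group
with quadratic Dehn function has solvable conjugacy problem; see \cite{OS06}.
Automatic groups have at most quadratic Dehn function, and their conjugacy
problem has been open since the beginning of the theory; see \cite{Epstein},
\cite[(H7)]{BMS} and \cite{Rees}. Olshanskii and Sapir \cite{OS20} have
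disproved the conjecture of Rips. We show that both questions have a positive
answer in dimension two.

\begin{theorem}\label{thm:main}
Let \(G\) be a finitely presented group of cohomological dimension at most two
whose Dehn function is at most quadratic. Then the conjugacy problem in \(G\) is
solvable. In particular, it is solvable in every automatic group of
cohomological dimension at most two.
\end{theorem}

The theorem applies to every finite aspherical presentation with quadratic Dehn
function. The hypothesis on the dimension cannot be dropped, by \cite{OS20}. Nor
can the quadratic bound be weakened to \(n^2\log n\): in \cite{OS06} there is a
multiple HNN extension of a free group, hence a two-dimensional group, with that
Dehn function and unsolvable conjugacy problem.

We deduce Theorem~\ref{thm:main} from a quantitative statement, which allows
torsion and needs the dimension hypothesis over only one field. We write
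\(u^g=g^{-1}ug\), and \(|g|\) for word length.

\begin{theorem}\label{thm:bound}
Let \(G\) be a finitely presented group whose Dehn function is at most
quadratic, and suppose that \(\cd_\K G\leq2\) for some field \(\K\). There is a
constant \(c\) with the following property. Let \(u,v\in G\) be conjugate
elements of infinite order, and let \(n\geq\max\{2,|u|+|v|\}\). Then:
\begin{enumerate}[(i)]
\item \(u^g=v\) for some \(g\) with \(|g|\leq2^{n^c}\);
\item the centraliser of \(u\) is generated by elements of length at most
\(2^{n^c}\).
\end{enumerate}
\end{theorem}

The closest earlier result is that of Olshanskii and Sapir \cite{OS06}, who
proved the conjecture of Rips for multiple HNN extensions of free groups.
Together with the quadratic isoperimetric inequality of Bridson and Groves
\cite{BridsonGroves}, their result covers free-by-cyclic groups. They also
describe a heuristic argument for the general conjecture, and our first step is
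modelled on it. One cuts open a conjugacy annulus, places many copies side by
side, and compares the area of the resulting disc with its perimeter. If the
disc were minimal, then the annulus would be narrow on average. In general it
need not be minimal.

In dimension two, fillings of loops by \emph{chains} can be chosen linearly and
equivariantly, an observation exploited by Gersten \cite{Gersten92,Gersten96}.
This makes the comparison rigorous, but produces a narrow chain in place of a
narrow annulus. A cross-section of the chain may be disconnected. For instance,
it may consist of two distant loops representing \(u^3\) and \(u^{-2}\), and
then it says nothing directly about \(u\). The main new ingredient deals with
this. Over the field \(\K(u)\), a vertex which is moved a short distance by some
power of \(u\) is the boundary of a small chain, however large the power. Using
this we confine the canonical filling of a suitable conjugacy rectangle to a
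neighbourhood of one path, and recover \(u\) itself from its cross-sections.

Our last theorem is not needed for the conjugacy problem, but comes from the
same point of view and holds in every finite dimension.

\begin{theorem}\label{thm:distortion}
Let \(G\) be an automatic group with \(\cd_\K G\leq d<\infty\) for some field
\(\K\). There is a constant \(c\) such that
\[
N\leq c\Bigl(1+\max_{0\leq j\leq N}|u^j|\Bigr)^d
\]
for every \(u\in G\) of infinite order and every \(N\geq1\). Consequently \(G\)
contains no Baumslag--Solitar group \(BS(p,q)\) with \(|p|\neq|q|\).
\end{theorem}

Gersten asked whether \(BS(1,2)\) can be a subgroup of an automatic group
\cite[(H9)]{BMS}. The answer was known to be negative for biautomatic groups
\cite{GerstenShort} and in dimension two \cite{Gersten92}. Our proof adapts
Gromov's argument for the topological overlap theorem \cite{Gromov}.

Section~\ref{sec:fillings} constructs the canonical fillings. In
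Section~\ref{sec:cover} we use them to find conjugating paths which stay mostly
in the thin part of a cyclic cover. Section~\ref{sec:local} contains the
localisation argument. Theorems~\ref{thm:main} and~\ref{thm:bound} are proved in
Section~\ref{sec:proof}, together with consequences for subgroups, finite
extensions and suspensions. Section~\ref{sec:distortion} proves
Theorem~\ref{thm:distortion} and can be read on its own.

\subsection{Torsion and higher dimensions}

We do not solve the conjugacy problem for all automatic groups. Linear
equivariant fillings are essential to the argument, and they are not available
in dimension three. In particular, Theorem~\ref{thm:main} does not contain the
main theorem of \cite{Martino}, whose groups have dimension at least three.
Similarly, Theorem~\ref{thm:distortion} leaves open the case of an automatic
group of infinite cohomological dimension over every field. We know of no such
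group.

Theorem~\ref{thm:bound} does not concern elements of finite order. They cause no
difficulty if they lie in finitely many conjugacy classes, and
Corollary~\ref{cor:classes} gives two natural cases where this happens.

\begin{remark}[Input convention]
The presentation is fixed, and the input is a pair of words. The constant \(c\)
of Theorem~\ref{thm:bound} is part of the algorithm, which simply tests all
conjugators up to the stated length.
\end{remark}

\section{Canonical fillings}\label{sec:fillings}
\subsection{Chains and supports}

Fix a finite presentation of \(G\), with generating set \(A\), and an integer
\(L\geq1\) bounding the lengths of the relators. Let \(X\) be the universal
cover of the presentation complex. Its vertex set is \(G\), with the word metric
\(d\), and \(G\) acts on the left, freely on cells.

We identify an edge path with the \(1\)-chain which it carries. For a chain
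\(S\) with coefficients in any ring, \(\#S\) is the number of cells in its
support; we call these the \emph{cells of \(S\)}. For an integral chain,
\(\|S\|\) is the \(\ell^1\)-norm. Given an integer-valued function \(f\) on
vertices, a \(2\)-cell \emph{straddles} the integer \(t\) if it has both a
vertex with \(f\leq t\) and a vertex with \(f>t\).

\begin{definition}\label{def:quadratic}
The group \(G\) has \emph{quadratic fillings} if there is \(K_0\geq1\) such that
every integral \(1\)-cycle \(z\) in \(X\) bounds an integral \(2\)-chain of norm
at most \(K_0\|z\|^2\).
\end{definition}

An integral cycle \(z\) is a sum of closed paths of total length \(\|z\|\), so a
quadratic Dehn function gives quadratic fillings. Until the end of
Section~\ref{sec:bound} we assume only that \(G\) is finitely presented, has
quadratic fillings, and satisfies \(\cd_\K G\leq2\). Unless stated otherwise,
chains have coefficients in \(\K\).

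\subsection{The filling operator}

\begin{lemma}[Canonical fillings]\label{lem:filling}
There are a \(\K G\)-linear map \(s:Z_1(X)\to C_2(X)\), with
\(\partial s=\mathrm{id}\), and an integer \(K\geq1\) with the following
property. If \(z\) is a closed edge path of length at most \(\ell\) through a
vertex \(x\), then
\begin{enumerate}[(i)]
\item \(\#s(z)\leq K\ell^2\);
\item every vertex of every cell of \(s(z)\) lies within \(K\ell\) of \(x\).
\end{enumerate}
\end{lemma}

\begin{proof}
The sequence
\[
0\longrightarrow Z_1(X)\longrightarrow C_1(X)\longrightarrow C_0(X)
\longrightarrow\K\longrightarrow0
\]
is exact and \(\cd_\K G\leq2\), so \(Z_1(X)\) is a projective \(\K G\)-module.
Choose a section \(s\) of the surjection \(\partial:C_2(X)\to Z_1(X)\). There
are finitely many orbits of \(2\)-cells \(e\). Hence \(s(\partial e)\) has a
uniformly bounded number of cells, all uniformly close to \(e\).

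Let \(b\) be an integral chain of least norm with \(\partial b=z\). Then
\(s(z)=s(\partial b)\) and \(\|b\|\leq K_0\ell^2\), which gives (i).

For (ii) it suffices to show that \(b\) lies within a constant multiple of
\(\ell\) of the path \(z\). This is the usual linear bound on filling radius;
compare \cite{Papasoglu}. For \(j\geq1\), let \(b_j\) be the restriction of
\(b\) to the cells all of whose vertices are at distance at least \(jL\) from
the path, and put \(m_j=\|b_j\|\). An edge of \(\partial b_j\) does not lie on
the path, so it lies on a cell of \(b-b_j\). It therefore lies on no cell of
\(b_{j+1}\). Thus \(\|\partial b_j\|\leq L(m_j-m_{j+1})\), and minimality of
\(b\) gives
\[
m_j\leq K_0L^2(m_j-m_{j+1})^2.
\]
If \(m_j>0\), it follows that
\[
\sqrt{m_j}-\sqrt{m_{j+1}}\geq\frac{m_j-m_{j+1}}{2\sqrt{m_j}}
\geq\frac1{2L\sqrt{K_0}}.
\]
Since \(\sqrt{m_1}\leq\ell\sqrt{K_0}\), we have \(m_j=0\) for
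\(j>1+2LK_0\ell\).
\end{proof}

\section{The cyclic cover}\label{sec:cover}
\subsection{A small chain between two loops}

Fix conjugate elements \(u,v\) of infinite order and an integer
\(n\geq\max\{2,|u|+|v|\}\). Let \(C\) be the centraliser of \(u\). A
\emph{conjugator} is an element \(g\) with \(u^g=v\), that is, \(ug=gv\).

Choose geodesic words for \(u\) and \(v\). They label a path \(a\) from \(1\) to
\(u\) and, for each conjugator \(g\), a path \(b_g\) from \(g\) to \(ug\). Any
edge path \(P\) from \(1\) to \(g\) then determines a closed path, the
\emph{conjugacy rectangle}
\[
z_P=(u-1)P+a-b_g.
\]

Put \(W=\langle u\rangle\backslash X\), and denote projection to \(W\) by a bar.
We have \(\pi_1(W)\cong\Z\). The paths \(\ol a\) and \(\ol b_g\) are closed, and
each generates \(H_1(W;\K)\cong\K\).

\begin{lemma}[The stacking lemma]\label{lem:stack}
Let \(g\) be a conjugator with \(|g|\geq n\). There is a \(2\)-chain \(T\) in
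\(W\) such that
\[
\partial T=\ol a-\ol b_g,\qquad \#T\leq16Kn|g|.
\]
\end{lemma}

\begin{proof}
Let \(P\) be a geodesic from \(1\) to \(g\). Put \(S=s(z_P)\) and \(T=\ol S\),
so that \(T\) has the required boundary. Let \(N=\lceil|g|/n\rceil\). The cycle
\((1+u+\dots+u^{N-1})z_P\) is carried by a closed path of length at most
\(Nn+2|g|\leq4|g|\). By linearity and equivariance its canonical filling is
\[
S_N=(1+u+\dots+u^{N-1})S,
\]
so \(\#S_N\leq16K|g|^2\).

Let \(e\) be a \(2\)-cell of \(X\) whose image has coefficient \(\lambda\neq0\)
in \(T\). For each residue \(i\) modulo \(N\), the coefficients in \(S_N\) of
the cells \(u^je\) with \(j\equiv i\) sum to \(\lambda\). At least one of them
is therefore non-zero. Hence \(N\cdot\#T\leq\#S_N\), and the bound follows.
\end{proof}

\subsection{Thin vertices and weighted paths}

\begin{definition}\label{def:thin}
A vertex \(x\) of \(X\) is \emph{\(r\)-thin} if \(d(x,u^kx)\leq r\) for some
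\(k\neq0\).

Fix an integer \(R\geq\max\{n,L\}\). An edge is \emph{light} if both its
endpoints are \(2R\)-thin, and \emph{heavy} otherwise. For an integer
\(w\geq1\), let \(d_w\) be the path metric on the \(1\)-skeleton in which light
edges have length \(1\) and heavy edges have length \(w\).
\end{definition}

These notions are invariant under \(C\), so they descend to \(W\). A vertex of
\(W\) is \(r\)-thin precisely when it lies on an essential closed path of length
at most \(r\). In particular, all edges of \(a\) and \(b_g\) are light. Note
also that \(d=d_1\leq d_w\leq wd\).

The constant in the next lemma does not depend on \(R\). Thus heavy edges can be
made very expensive at little cost.

\begin{lemma}\label{lem:weighted}
Put \(K_1=17KL^2\). Every conjugator \(g\) with \(|g|\geq n\) satisfies
\[
d_R(\langle u\rangle,g)\leq K_1n|g|.
\]
\end{lemma}

\begin{proof}
Let \(f\) be the \(d_R\)-distance from \(\ol1\) in \(W\), so that
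\(f(\ol g)=d_R(\langle u\rangle,g)\). Take \(T\) from Lemma~\ref{lem:stack}. For
a cell \(e\) of \(T\), put \(\omega(e)=1\) if all its edges are light, and
\(\omega(e)=R\) otherwise. The cell \(e\) straddles at most \(L\omega(e)\)
integers. Hence, putting
\[
\mu(t)=\sum_{\substack{e\text{ a cell of }T\\ e\text{ straddles }t}}
\frac1{\omega(e)},
\]
we have \(\sum_t\mu(t)\leq L\cdot\#T\).

We claim that \(\mu(t)\geq1/L\) for every integer \(t\) with
\(|u|\leq t<f(\ol g)-|v|\). For such \(t\), we have \(f\leq t\) on \(\ol a\) and
\(f>t\) on \(\ol b_g\). Let \(T_t\) be the restriction of \(T\) to the cells
having a vertex with \(f\leq t\), and consider the cycle
\[
\zeta=\ol a-\partial T_t=\ol b_g+\partial(T-T_t).
\]
By the second expression, both endpoints of each edge of \(\zeta\) have \(f>t\).
By the first, that edge then lies on a cell of \(T\) which straddles \(t\).
Moreover, \(\zeta\) is homologous to \(\ol a\), and is a linear combination of
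simple closed paths in its support. One of these, say \(\lambda\), must be
essential.

If \(\lambda\) has length at most \(R\), then some straddling cell \(e\) has an
\(R\)-thin vertex. All vertices of \(e\) are then \((R+L)\)-thin, so
\(\omega(e)=1\) and \(\mu(t)\geq1\). Otherwise more than \(R/L\) cells of \(T\)
straddle \(t\), and \(\mu(t)\geq1/L\). This proves the claim.

Summing over \(t\) gives \(f(\ol g)-n\leq L^2\cdot\#T\leq16KL^2n|g|\).
\end{proof}

\section{Localisation}\label{sec:local}
\subsection{Localising a canonical filling}

Let \(g\neq1\) be a conjugator, and let \(P\) be an edge path with vertices
\[
1=p_0,p_1,\dots,p_m=g.
\]
Call the index \(i\) \emph{marked} if \(p_i\) is \(2R\)-thin. Both \(0\) and
\(m\) are marked. A \emph{gap} is a pair \((i,j)\) of consecutive marked
indices, and its \emph{length} is \(j-i\). In a gap of length at least two,
every edge is heavy.

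The sides \(P\) and \(uP\) of the conjugacy rectangle may be far apart in \(X\).
The next proposition shows that the canonical filling nevertheless stays close
to \(\ol P\) in \(W\), except near long gaps. We have no control over the powers
of \(u\) which make the marked vertices thin, and the estimate does not involve
them.

\begin{proposition}[Localisation]\label{prop:local}
For each gap \((i,j)\) there is a closed edge path \(z_{ij}\) through \(p_j\),
of length at most \(12\max\{j-i,R\}\), such that every cell of \(s(z_P)\) is a
\(\langle u\rangle\)-translate of a cell of some \(s(z_{ij})\).
\end{proposition}

\begin{proof}
For each marked \(i\), choose \(k_i\neq0\) and a path \(a_i\) of length at most
\(2R\) from \(p_i\) to \(u^{k_i}p_i\). At the two ends take \(k_0=k_m=1\),
\(a_0=a\) and \(a_m=b_g\).

Let \((i,j)\) be a gap, and let \(P_{ij}\) be the subpath from \(p_i\) to
\(p_j\). Then
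\[
e_{ij}=-P_{ij}+a_i+u^{k_i}P_{ij}
\]
is a path from \(p_j\) to \(u^{k_i}p_j\), of length at most \(2(j-i)+2R\). Since
powers of \(u\) commute,
\[
z_{ij}=a_j+u^{k_j}e_{ij}-u^{k_i}a_j-e_{ij}
\]
is a closed path through \(p_j\). Its length is at most \(4(j-i)+8R\).

The ring \(\Lambda=\K[u,u^{-1}]\) is an integral domain. Each \(C_r(X)\) is a
free \(\Lambda\)-module, with one basis element for each \(r\)-cell of \(W\). We
may therefore calculate in \(\K(u)\otimes_\Lambda C_1(X)\), which contains
\(C_1(X)\). There,
\[
\frac{z_{ij}}{(u^{k_i}-1)(u^{k_j}-1)}
=P_{ij}+\frac{a_i}{u^{k_i}-1}-\frac{a_j}{u^{k_j}-1}.
\]
The sum over all gaps telescopes, giving
\[
\sum_{(i,j)}\frac{z_{ij}}{(u^{k_i}-1)(u^{k_j}-1)}
=P+\frac{a-b_g}{u-1}=\frac{z_P}{u-1}.
\]
Clear denominators and apply the \(\Lambda\)-linear map \(s\). We obtain
\[
q\,s(z_P)=\sum_{(i,j)}q_{ij}\,s(z_{ij}),
\qquad q,q_{ij}\in\Lambda,\quad q\neq0.
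\]
Suppose that the coordinate corresponding to some \(2\)-cell of \(W\) vanishes
in every \(s(z_{ij})\). Then it vanishes in \(q\,s(z_P)\). Since \(\Lambda\) is
a domain, it vanishes in \(s(z_P)\), as required.
\end{proof}

\subsection{Cross-sections and types}

\begin{lemma}[Cross-sections]\label{lem:section}
Let \(f:G\to\Z\) be \(\langle u\rangle\)-invariant and strictly increasing along
\(P\). Let \(t\) be an integer such that \(f\leq t\) on \(a\) and \(f>t\) on
\(b_g\), and let \(p\) be the first vertex of \(P\) with \(f(p)>t\). There is an
edge path from \(p\) to \(up\), each edge of which lies on a cell of \(s(z_P)\)
straddling \(t\).
\end{lemma}

\begin{proof}
Put \(S=s(z_P)\), and let \(S_t\) be its restriction to the cells having a
vertex with \(f\leq t\). Let \(P'\) be the initial segment of \(P\) ending at
\(p\). The restriction of \(z_P\) to the edges having an endpoint with
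\(f\leq t\) is
\[
z_t=a+(u-1)P',
\]
and \(\partial z_t=up-p\). Consider
\[
\eta=z_t-\partial S_t=\partial(S-S_t)-(z_P-z_t).
\]
By the second expression, both endpoints of each edge of \(\eta\) have \(f>t\).
By the first, that edge lies on a cell of \(S\) straddling \(t\). Since
\(\partial\eta=up-p\), the vertices \(p\) and \(up\) lie in the same component
of the support of \(\eta\).
\end{proof}

The path in Lemma~\ref{lem:section} may be very long. What we shall control is
the size of its image in \(W\), and this is enough.

\begin{definition}
A vertex \(p\) of \(X\) is \emph{\(M\)-controlled} if there is an edge path from
\(p\) to \(up\) whose image in \(W\) has at most \(M\) distinct edges.
\end{definition}

\begin{lemma}[Counting types]\label{lem:types}
The \(M\)-controlled vertices lie in at most
\[
\tau(M)=2(M+1)\bigl(|A|(M+1)^2\bigr)^M
\]
cosets \(Cp\).
\end{lemma}

\begin{proof}
For each \(M\)-controlled vertex \(p\), choose such a path. Its image is a
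connected graph \(U_p\), based at \(\ol p\), with at most \(M\) edges, which are
oriented and labelled by \(A\). There are at most \(\tau(M)/2\) isomorphism
types of such based labelled graphs.

The label of any closed path at \(\ol p\) in \(W\) represents an element of
\(p^{-1}\langle u\rangle p\). The chosen path has label representing
\(p^{-1}up\). Hence the labels of the based closed paths in \(U_p\) represent
exactly the subgroup \(\langle p^{-1}up\rangle\). The type of \(U_p\) thus
determines this infinite cyclic subgroup, and leaves two possibilities for
\(p^{-1}up\). Finally, \(p^{-1}up\) determines \(Cp\).
\end{proof}

\section{The conjugacy problem}\label{sec:proof}
\subsection{Bounding conjugators}\label{sec:bound}

We now choose \(R\). Put \(\varepsilon=1/(192K)\), let \(J\) be the least
integer such that
\[
(1+\varepsilon)^J>K_1n\qquad\text{and}\qquad2^J\geq L,
\]
and put \(R=2^J\). Then \(R\geq\max\{n,L\}\), and \(R\) is bounded by a
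polynomial in \(n\) depending only on the constants already fixed. Put
\[
M=144KLR^2(24KR^2+1),\qquad B=4\bigl(R\,\tau(M)+2R+1\bigr).
\]
Since \(n\geq2\), we have \(n\leq B\leq2^{n^c}\) for a constant \(c\)
independent of \(u\), \(v\) and \(n\).

The following statement covers both parts of Theorem~\ref{thm:bound}.

\begin{proposition}\label{prop:key}
Let \(H\) be a subgroup with \(u\in H\leq C\), and let \(\Omega\) be a non-empty
set of conjugators with \(H\Omega=\Omega\). At least one of the following holds.
\begin{enumerate}[(a)]
\item The set \(\Omega\) contains an element of length at most \(B\).
\item There are \(w\geq1\) and \(h\in C\setminus H\) with
\(d_w(H,h)<d_w(H,\Omega)\).
\end{enumerate}
\end{proposition}

\begin{proof}
Let \(D\) be the least length of an element of \(\Omega\), and suppose that
\(D>B\).

\smallskip
\noindent\emph{Choosing the weight.}
Put \(F(w)=d_w(H,\Omega)\). Then \(F(1)=D\), and \(F(R)\leq K_1nD\) by
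Lemma~\ref{lem:weighted}. By the choice of \(J\), there is
\(w\in\{2,4,\dots,2^J\}\) such that
\[
F(w)\leq(1+\varepsilon)F(w/2).
\]
Fix this \(w\) and write \(F=F(w)\), so that \(F\geq D\).

Choose an edge path \(P\) of \(d_w\)-length \(F\) from \(1\) to some
\(g\in\Omega\). Let \(\theta\) be its number of heavy edges. Measuring the same
path in \(d_{w/2}\) gives \(F(w/2)\leq F-w\theta/2\). Therefore
\begin{equation}\label{eq:heavy}
w\theta\leq2\varepsilon F.
\end{equation}

Define \(f(x)=d_w(H,x)\). This function is \(H\)-invariant and changes by at
most \(w\) along any edge. Since \(P\) is minimising, \(f(p_i)\) is the
\(d_w\)-length of the initial segment ending at \(p_i\). In particular, \(f\) is
strictly increasing along \(P\). As \(a\) and \(b_g\) consist of light edges, we
have \(f\leq n\) on \(a\) and \(f\geq F-n\) on \(b_g\).

\smallskip
\noindent\emph{Discarding the long gaps.}
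Let the closed paths \(z_{ij}\) be given by Proposition~\ref{prop:local}. Call a
gap \emph{long} if its length exceeds \(R\), and \emph{short} otherwise.

Suppose that \((i,j)\) is long, of length \(r\). By
Lemma~\ref{lem:filling}(ii), the values of \(f\) on the cells of \(s(z_{ij})\)
differ from \(f(p_j)\) by at most \(12Krw\). These cells therefore straddle at
most \(24Krw\) integers in all. Long gaps consist of heavy edges. So, by
\eqref{eq:heavy}, the number of integers straddled by cells coming from long
gaps is at most
\[
24Kw\theta\leq48K\varepsilon F=F/4.
\]
Call an integer \(t\) \emph{good} if it is not one of these and
\(n\leq t<F/2-R\). Since \(F>B\), the number of good integers is at least
\[
F/4-2R-1>R\,\tau(M).
\]

\smallskip
\noindent\emph{Good integers give controlled vertices.}
Let \(t\) be good, and let \(p\) be the first vertex of \(P\) with \(f(p)>t\).
Lemma~\ref{lem:section} gives a path from \(p\) to \(up\) along cells of
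\(s(z_P)\) which straddle \(t\). By Proposition~\ref{prop:local} and the
invariance of \(f\), each such cell is a \(\langle u\rangle\)-translate of a
cell of some \(s(z_{ij})\) which also straddles \(t\). The gap \((i,j)\) is
short, because \(t\) is good. Hence
\[
|f(p_j)-t|\leq12KRw\leq12KR^2.
\]
Since \(f\) is integer-valued and strictly increasing along \(P\), at most
\(24KR^2+1\) gaps can occur. Each contributes at most \(144KR^2\) cells, by
Lemma~\ref{lem:filling}(i), and each cell has at most \(L\) edges. Thus \(p\) is
\(M\)-controlled. Moreover, \(f(p)\leq t+w<F/2\).

\smallskip
\noindent\emph{Conclusion.}
At most \(w\leq R\) good integers give the same vertex. So \(P\) has more than
\(\tau(M)\) vertices which are \(M\)-controlled and satisfy \(f<F/2\). By
Lemma~\ref{lem:types}, two distinct such vertices \(p,p'\) satisfy \(p'=hp\) for
some \(h\in C\). Since \(f(p)\neq f(p')\), we have \(h\notin H\). Finally,
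\(d_w\) is \(C\)-invariant, so
\[
d_w(H,h)\leq d_w(1,p')+d_w(hp,h)=f(p')+f(p)<F.
\]
This is (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
For (i), apply Proposition~\ref{prop:key} with \(H=C\) and with \(\Omega\) the
set of all conjugators. Alternative (b) is impossible, so (a) holds.

For (ii), note that \(|v|\) may be replaced by \(|u|\) at the cost of doubling
\(n\), which only changes \(c\). So take \(v=u\), and let \(H\) be generated by
the elements of \(C\) of length at most \(B\). This subgroup contains \(u\). If
\(H\neq C\), apply the proposition with \(\Omega=C\setminus H\). Alternative (a)
contradicts the definition of \(H\). Alternative (b) is impossible because
\(h\in\Omega\). Hence \(H=C\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A group of finite cohomological dimension is torsion-free, and
\(\cd_\Q G\leq\cd G\leq2\). The quadratic Dehn function gives a solution to the
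word problem. Theorem~\ref{thm:bound}(i) then reduces conjugacy of non-trivial
elements to finitely many instances of the word problem. Automatic groups are
finitely presented and have at most quadratic Dehn function
\cite[Theorem~2.3.12]{Epstein}, which gives the last assertion.
\end{proof}

\subsection{Subgroups, finite extensions and suspensions}

Solvability of the conjugacy problem can be lost on passing to a subgroup or an
overgroup of index two \cite{CollinsMiller}. In our setting it is much more
stable.

\begin{corollary}\label{cor:classes}
The conjugacy problem is solvable in each of the following groups \(\Gamma\).
\begin{enumerate}[(i)]
\item A finitely presented subgroup of a group which has a finite
two-dimensional classifying space and at most quadratic Dehn function.
\item A group with at most quadratic Dehn function which acts properly,
cocompactly and cellularly on a contractible \(2\)-complex.
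\item A group with a normal subgroup of prime-power index satisfying the
hypotheses of Theorem~\ref{thm:main}.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), the group \(\Gamma\) inherits a solvable word problem and the bound on
the dimension. By Gersten's subgroup theorem, its homological filling function
is dominated by that of the ambient group \cite{Gersten96}; see also
\cite[Theorem~1.1]{HMP}. So \(\Gamma\) has quadratic fillings, which is all that
the proof of Theorem~\ref{thm:bound} uses.

In (ii) and (iii) we have \(\cd_\Q\Gamma\leq2\), and the Dehn function is at
most quadratic. Thus Theorem~\ref{thm:bound} deals with elements of infinite
order. It suffices to show that there are finitely many conjugacy classes of
elements of finite order. Indeed, their orders are then bounded, so they can be
recognised, and the class of each can be found by enumerating the conjugates of
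a fixed list of representatives.

In (ii), this follows from cocompactness, because a finite solvable group acting
on an acyclic \(2\)-complex fixes a point \cite{CasacubertaDicks}. In (iii), the
normal subgroup is torsion-free and of type \(FP\), so all finite subgroups of
\(\Gamma\) have prime-power order. A group which is virtually of type \(FP\) has
finitely many conjugacy classes of such subgroups \cite[IX.13.2]{Brown}.
\end{proof}

This gives a counterpart of the finite-outer case of \cite{Martino}, with a
fibre which need not be hyperbolic.

\begin{corollary}\label{cor:suspension}
Let \(G\) satisfy the hypotheses of Theorem~\ref{thm:main} and have trivial
centre. If \(\phi\in\Aut(G)\) has prime-power order in \(\Out(G)\), then
\(G\rtimes_\phi\langle t\rangle\) has solvable conjugacy problem.
\end{corollary}

\begin{proof}
Let \(m\) be the order, so that \(\phi^m\) is conjugation by some \(x\in G\).
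Since the centre is trivial, \(\phi(x)=x\), and so \(z=t^mx^{-1}\) is central in
the suspension. The quotient by \(\langle z\rangle\) contains \(G\) as a normal
subgroup of index \(m\). It has solvable conjugacy problem by
Corollary~\ref{cor:classes}(iii). By the height lemma
\cite[Lemma~2.1.2]{Martino}, two elements of the suspension are conjugate if and
only if they have the same \(t\)-exponent and conjugate images in this quotient.
\end{proof}

\section{Distortion in finite dimension}\label{sec:distortion}

In this section \(G\) is automatic and \(\cd_\K G\leq d\). We use automaticity
only through the following consequence of \cite[Chapter~2]{Epstein}. There are a
constant \(\kappa\) and maps \(\pi_t:G\to G\), for integers \(t\geq0\), such
that
\begin{enumerate}[(i)]
\item \(\pi_0(g)=1\), and \(\pi_t(g)=g\) whenever \(t\geq\kappa(|g|+1)\);
\item each \(\pi_t\) is \(\kappa\)-Lipschitz;
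\item \(\pi_t(g)\) and \(\pi_{t+1}(g)\) are at distance at most \(\kappa\).
\end{enumerate}
Here \(\pi_t(g)\) is the vertex reached at time \(t\) by the normal form of
\(g\), in an automatic structure with uniqueness.

\subsection{A sparse chain map}

Let \(\mathcal B\) be the standard free resolution of \(\K\) over \(\K G\). Thus
\(\mathcal B_j\) has as a \(\K\)-basis the tuples in \(G^{j+1}\), which we call
\emph{\(j\)-simplices}. The diameter of a simplex is that of its set of entries.

\begin{lemma}\label{lem:sparse}
There are constants \(r,K_2\) and an equivariant, augmentation-preserving chain
map \(\psi:\mathcal B\to\mathcal B\), vanishing in degrees greater than \(d\),
with the following property. For each \(j\)-simplex \(\sigma\), the chain
\(\psi(\sigma)\) involves at most \(K_2(1+\diam\sigma)^j\) simplices, each of
diameter at most \(r\).
\end{lemma}

\begin{proof}
We first use the coning construction of Epstein and Thurston
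\cite[Chapter~10]{Epstein} to build an equivariant chain map
\(\varphi:\mathcal B\to\mathcal B\), equal to the identity in degree zero.
Writing \(m=1+\diam\sigma\), we require that \(\varphi(\sigma)\) involve
\(O(m^j)\) simplices of diameter \(O(1)\), all within \(O(m)\) of \(\sigma\).
The implied constants depend only on \(j\).

Suppose that this is done below degree \(j\). It suffices to define
\(\varphi(\sigma)\) when the first entry of \(\sigma\) is \(1\). The chain
\(z=\varphi(\partial\sigma)\) is a reduced cycle. It involves \(O(m^{j-1})\)
simplices of bounded diameter, within \(O(m)\) of \(1\). Hence \(\pi_Tz=z\) for
some \(T=O(m)\). The usual prism operator expresses \(\pi_{t+1}z-\pi_tz\) as the
boundary of \(O(m^{j-1})\) simplices, whose diameters are bounded by (ii) and
(iii). Also, \(\pi_0z\) is the boundary of a multiple of \((1,\dots,1)\). Let
\(\varphi(\sigma)\) be the sum of this multiple and the prisms for
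\(0\leq t<T\).

Since \(\cd_\K G\leq d\), there is an equivariant augmentation-preserving chain
map \(\chi:\mathcal B\to\mathcal B\) which factors through a projective
resolution of length at most \(d\). Put \(\psi=\chi\varphi\). There are finitely
many orbits of \(j\)-simplices of any given diameter, so \(\psi\) has the
required properties.
\end{proof}

\subsection{Overlap}

The next lemma is a version of Gromov's overlap argument \cite{Gromov}; compare
the exposition in \cite{DKW}.

\begin{lemma}[Overlap]\label{lem:overlap}
There is \(\delta>0\) with the following property. For every non-empty finite
set \(E\subseteq G\), there are \(j\leq d\) and a \(j\)-simplex \(\rho\) which
appears in \(\psi(\sigma)\) for at least \(\delta|E|^{j+1}\) of the tuples
\(\sigma\in E^{j+1}\).
\end{lemma}

\begin{proof}
For a cochain \(\xi:E^{j+1}\to\K\), let \(\nu(\xi)\) be the proportion of tuples
on which it is non-zero. Write \(\partial^*\) for the coboundary. If \(j\geq1\)
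and \(\xi\) is a cocycle, then for each \(x\in E\) the cochain
\(\sigma\mapsto\xi(x,\sigma)\) is a primitive of \(\xi\). Averaging over \(x\)
shows that \(\xi\) has a primitive \(\eta\) with \(\nu(\eta)\leq\nu(\xi)\).

From now on \(\rho\) and \(\rho'\) denote simplices of diameter at most \(r\),
and \([\rho':\rho]\) is the coefficient of \(\rho\) in \(\partial\rho'\). There
is \(V\) such that each \(\rho\) of dimension at most \(d\) has
\([\rho':\rho]\neq0\) for at most \(V\) simplices \(\rho'\). Choose \(\delta>0\)
with \(\delta(1+V+\dots+V^d)<1\).

Let \(\xi_\rho(\sigma)\) be the coefficient of \(\rho\) in \(\psi(\sigma)\).
Since \(\psi\) is a chain map,
\[
\partial^*\xi_\rho=\sum_{\rho'}[\rho':\rho]\,\xi_{\rho'}.
\]
Suppose, for a contradiction, that \(\nu(\xi_\rho)<\delta\) for every \(\rho\).

We construct cochains \(\eta_\rho\), for \(\dim\rho\geq1\), by descending
induction on \(j=\dim\rho\), so that
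\[
\partial^*\eta_\rho=\zeta_\rho,\qquad\text{where}\qquad
\zeta_\rho=\xi_\rho-\sum_{\rho'}[\rho':\rho]\,\eta_{\rho'}.
\]
For \(j>d\) we have \(\xi_\rho=0\), and we take \(\eta_\rho=0\). Given the
cochains in higher dimensions, \(\zeta_\rho\) is a cocycle, because
\(\partial^2=0\). If \(j\geq1\), choose a primitive \(\eta_\rho\) with
\(\nu(\eta_\rho)\leq\nu(\zeta_\rho)\). Inductively,
\[
\nu(\zeta_\rho)\leq\delta(1+V+\dots+V^{d-j})\qquad(0\leq j\leq d).
\]
Only finitely many \(\xi_\rho\) are non-zero, so the same is true of the
\(\eta_\rho\).

When \(\rho\) is a vertex, the cocycle \(\zeta_\rho\) is a constant function on
\(E\) with \(\nu(\zeta_\rho)<1\). It is therefore zero. Now sum \(\zeta_\rho\)
over all vertices \(\rho\). The terms \(\xi_\rho\) sum to the constant function
\(1\), since \(\psi\) preserves the augmentation. The remaining terms sum to
zero, since the boundary of a \(1\)-simplex has augmentation zero. This is a
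contradiction.
\end{proof}

\begin{proposition}\label{prop:doubling}
There is a constant \(K_3\) such that every non-empty finite set
\(E\subseteq G\) satisfies
\[
|E|\leq K_3\left(\frac{|E\cdot E|}{|E|}\right)^{d+1}(1+\diam E)^d.
\]
\end{proposition}

\begin{proof}
Take \(j\) and \(\rho\) from Lemma~\ref{lem:overlap}. Count the pairs
\((\sigma,\rho')\) such that \(\sigma\in(gE)^{j+1}\) for some \(g\in E\), and
\(\rho'\) appears in \(\psi(\sigma)\).

The simplices \(g\rho\), for \(g\in E\), are distinct. By equivariance, each
belongs to at least \(\delta|E|^{j+1}\) pairs. On the other hand, there are at
most \(|E\cdot E|^{j+1}\) choices of \(\sigma\), each of diameter at most
\(\diam E\). Lemma~\ref{lem:sparse} now gives
\[
\delta|E|^{j+2}\leq K_2|E\cdot E|^{j+1}(1+\diam E)^j.
\]
Since \(j\leq d\), the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distortion}]
Apply Proposition~\ref{prop:doubling} to \(E=\{1,u,\dots,u^N\}\). Here
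\(|E\cdot E|\leq2|E|\) and \(\diam E=\max_{0\leq j\leq N}|u^j|\), which gives
the inequality.

Suppose that \(u\) has infinite order and that \(t^{-1}u^pt=u^q\), where
\(0<|p|<|q|\). Write \(j=qj'+i\), with \(|i|<|q|\) and \(|j'|\leq|j|/|q|\). Then
\[
u^j=t^{-1}u^{pj'}t\,u^i.
\]
Iterating gives \(|u^j|=O(\log|j|)\), which contradicts the inequality for large
\(N\).
\end{proof}

\end{document}
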